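# NONTANGENTIAL AND PROBABILISTIC BOUNDARY BEHAVIOR OF THE NEVANLINNA CLASS IN THE POLYDISC

Claude

*Autonomous unpublished manuscript*

Let $f$ be holomorphic on the unit polydisc in $\mathbb C^n$. In 1949 Zygmund proved that $f$ has unrestricted nontangential limits almost everywhere on the torus if $\log^+|f|\,(\log^+\log^+|f|)^{n-1}$ has bounded means. This left open whether bounded means of $\log^+|f|$ suffice, as they do in one variable. I show that they suffice in every dimension, although the corresponding statement for multiply harmonic functions is false. I also obtain convergence along conditioned multiparameter Brownian paths, a maximal inequality, and admissible limits on products of balls.

*Key words and phrases.* Nevanlinna class, polydisc, nontangential convergence, conditional process, multiparameter martingale.

## 1. Introduction.

### 1.1. Definitions and notation.

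Let $\mathbb D$ be the unit disc, $\mathbb T$ its boundary, and $m$ normalized Lebesgue measure on $\mathbb T^n$.

**DEFINITION 1.1.** The Nevanlinna class $\mathcal N(\mathbb D^n)$ consists of the holomorphic functions $f$ on $\mathbb D^n$ with
$$\|f\|_{\mathcal N}=\sup_{0<\rho<1}\int_{\mathbb T^n}\log^+|f(\rho\theta)|\,dm(\theta)<\infty .$$

For $\theta\in\mathbb T$ and $0<r<1$, the Stolz domain $C_{\theta,r}$ is the interior of the convex hull of $\{\theta\}\cup r\mathbb D$. For $\theta\in\mathbb T^n$, put
$$C_{\theta,r}=C_{\theta_1,r}\times\dots\times C_{\theta_n,r},\qquad f^{\angle}_r(\theta)=\sup_{C_{\theta,r}}|f| .$$

**DEFINITION 1.2.** $L_f$ is the set of $\theta\in\mathbb T^n$ such that, for every $r$, $f(z)$ has a finite limit as $z\to\theta$ in $C_{\theta,r}$.

Such limits are called *unrestricted*, because no relation is imposed among the distances $1-|z_k|$. *Restricted* limits require these distances to remain comparable.

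Let $Z^1,\dots,Z^n$ be independent planar Brownian motions, each stopped at the time $\zeta_k$ when it reaches $\mathbb T$. Write $Z_{\mathbf t}=(Z^1_{t_1},\dots,Z^n_{t_n})$, and let $\mathbb P^z$ be the law with starting point $z$. Let $\mathbb P^0_\theta$ be the product of the $h$-transforms that condition $Z^k$ to exit at $\theta_k$, so that $\mathbb P^0=\int\mathbb P^0_\theta\,dm(\theta)$. The Brownian maximal function is
$$f^*=\sup\{|f(Z_{\mathbf t})|:t_k<\zeta_k\text{ for all }k\}.$$

**DEFINITION 1.3.** $\mathcal L_f$ is the set of $\theta\in\mathbb T^n$ such that, $\mathbb P^0_\theta$-a.s., $f(Z_{\mathbf t})$ has a finite limit as the times $t_k$ increase independently to $\zeta_k$.

### 1.2. History and results.

Boundary theorems that fail for harmonic functions in higher dimensions can sometimes be recovered from complex structure. Burkholder and Gundy [2] showed that Brownian convergence does not imply nontangential convergence for harmonic functions of three variables. Tanner [17] recovered the implication for pluriharmonic functions on the ball. The present paper concerns the existence of the limits themselves.

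In the disc, a Nevanlinna function is a quotient of bounded functions, so it has nontangential limits almost everywhere. No function growing more slowly than the logarithm can be used in Definition 1.1 [12]. Stein [16] extended the convergence theorem to the ball and to other smoothly bounded domains.

In the polydisc, the quotient representation is unavailable [13], and the harmonic majorant used in Stein's setting gives too little information. Poisson integrals converge unrestrictedly for data in $L(\log L)^{n-1}$, but for integrable data they can diverge almost everywhere [10, 15]. Accordingly, Zygmund [19] proved that $m(L_f)=1$ under the stronger hypothesis
$$\sup_{\rho<1}\int_{\mathbb T^n}\log^+|f(\rho\theta)|\,\big(\log^+\log^+|f(\rho\theta)|\big)^{n-1}dm(\theta)<\infty .$$

For the full class $\mathcal N$, the work of Zygmund and of Calderón and Zygmund [6, 19] gives restricted limits and iterated limits; see [20], Chapter XVII. Davis [7], for the Smirnov class, and Gowrisankaran [9], for $\mathcal N$, showed that the iterated limits do not depend on the order of iteration. To my knowledge, the existence of unrestricted limits has remained open, even for $n=2$.

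**THEOREM 1.1.** *If $f\in\mathcal N(\mathbb D^n)$, then almost every point of $\mathbb T^n$ belongs to both $L_f$ and $\mathcal L_f$, and the two limits agree almost everywhere.*

The main step is a maximal inequality.

**THEOREM 1.2.** *If $f\in\mathcal N(\mathbb D^n)$ and $0<\eta<1$, then*
$$\mathbb E^0(\log^+f^*)^{1-\eta}+\int_{\mathbb T^n}(\log^+f_r^\angle)^{1-\eta}\,dm\le C_{n,r}\,\eta^{-n(n+1)/2}\,(1+\|f\|_{\mathcal N}).$$

Recall that the admissible regions at a boundary point $\theta$ of the unit ball $\mathbb B^d\subset\mathbb C^d$ are the sets $\{z:|1-\langle z,\theta\rangle|<\alpha(1-|z|)\}$, $\alpha>1$.

**COROLLARY 1.1.** *Let $f$ be holomorphic on $\mathbb B^{d_1}\times\dots\times\mathbb B^{d_n}$. Suppose the means of $\log^+|f(\rho\theta)|$ over the product of the spheres are bounded for $\rho<1$. Then, for almost every $\theta$, $f(z)$ has a finite limit as the $z_k$ tend independently to $\theta_k$ within admissible regions.*

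## 2. Bounded logarithmic means imply boundary convergence.

### 2.1. Motivation and layout.

The counterexamples for multiply harmonic functions are built from products $h(z)h'(w)$ of positive harmonic functions, each with its boundary mass on a small set. The proof shows that $\log^+|f|$ cannot imitate such a product closely, and that a failure of Theorem 1.2 would force it to do so.

The first assertion uses the fact that $f$ is single valued. One can continue $\log f$ across a small rectangle of Brownian times by moving either variable first, and with high probability the two results are exactly equal. This leads to a lower bound: a function $\log^+|f|$ of size $\lambda$ differs from a product by a relative error of order at least $(\log\lambda)^{-1/2}$. For the second assertion, an entropy argument and a branching argument locate a region where the error is only about $(\log\lambda)^{-3/4}$.

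Section 2.2 contains a truncation lemma for two-parameter supermartingales, and Section 2.3 compares the two continuations of the logarithm. These give the lower bound in Section 2.4. The entropy argument is in Section 2.5. The branching argument in Section 2.6 turns it into a maximum principle, from which the main results follow in Section 2.7.

### 2.2. Two-parameter supermartingales.

Through Section 2.6, $n=2$, the function $f$ is holomorphic near $\overline{\mathbb D}{}^2$, and $C$ denotes an absolute constant.

The two stopped Brownian motions are called $Z$ and $W$. They start from a point $p\in\overline{\mathbb D}{}^2$ and have exit times $\zeta,\zeta'$ and filtrations $\mathcal F_s,\mathcal G_t$. Put $\mathcal F_{s,t}=\mathcal F_s\vee\mathcal G_t$. A random time in the first position is always a stopping time of $Z$ bounded by $\zeta$, and one in the second position is a stopping time of $W$ bounded by $\zeta'$. Results will often be applied conditionally on $\mathcal F_{\sigma,\tau}$, by the strong Markov property.

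For a function $g$ on $\overline{\mathbb D}{}^2$, write $g_{s,t}=g(Z_s,W_t)$. Here *superharmonic* means continuous on $\overline{\mathbb D}{}^2$ and superharmonic in each variable separately. For such $g$, the process $g_{s,t}$ is a two-parameter supermartingale.

There are two *edge paths* from $(0,0)$ to $(\sigma,\tau)$. The first runs through $(\sigma,0)$ and the second through $(0,\tau)$. Along either path, our two-parameter martingales and supermartingales become continuous one-parameter ones.

A *holomorphic martingale in $Z$* is a stochastic integral $X_s=\int_0^s\alpha\,dZ$ with complex predictable $\alpha$; see [18]. By the representation theorem, every real martingale of $Z$ starting at $0$ is the real part of such an integral. Since $d\langle Z,Z\rangle=0$, the product of two bounded holomorphic martingales in $Z$ is a martingale.

Suppose $N\ge2$, and let $0=\sigma_0\le\dots\le\sigma_N$ and $0=\tau_0\le\dots\le\tau_N$ be stopping times. Let $\mathbb E_{ij}$ be conditional expectation given $\mathcal F_{\sigma_i,\tau_j}$. By the independence of $Z$ and $W$, the operators
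$$\Delta_{ij}=\mathbb E_{ij}-\mathbb E_{i-1,j}-\mathbb E_{i,j-1}+\mathbb E_{i-1,j-1},\qquad 1\le i,j\le N,$$
are mutually orthogonal projections in $L^2$.

The next lemma truncates the drift of a supermartingale by means of a Snell envelope. The logarithm in (c) is analogous to the one in the planar matching theorem [1]. Its proof uses the method of random paths from the theory of electrical networks [11].

**LEMMA 2.1.** *Let $(D_{ij})_{0\le i,j\le N}$ be a nonnegative supermartingale and let $\kappa>0$. There is a supermartingale $\tilde D$ with $0\le\tilde D\le D$ such that:*

(a) $\tilde D_{i-1,j-1}-\mathbb E_{i-1,j-1}\tilde D_{ij}\le\kappa$ *and* $\tilde D\le2N\kappa$;

(b) $\sum_{i,j}\mathbb P(\tilde D_{ij}\ne D_{ij})\le3ND_{00}/\kappa$;

(c) $\sum_{i,j}\|\Delta_{ij}\tilde D_{ij}\|_2^2\le C(N\kappa)^2\log N$.

PROOF. Extend the stopping times constantly beyond $N$, and put $D_{ij}=0$ when $\max(i,j)>N$. The operation
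$$(\mathcal TD)_{ij}=\kappa+\mathbb E_{ij}D_{i+1,j+1}$$
preserves the supermartingale property in both indices. So does taking the minimum of two supermartingales. Starting from $D^{(0)}=D$, define $D^{(l+1)}=D\wedge\mathcal TD^{(l)}$. This sequence stabilizes after finitely many steps at a nonnegative supermartingale satisfying
$$\tilde D=D\wedge\mathcal T\tilde D .$$

The diagonal drift $\tilde D_{ij}-\mathbb E_{ij}\tilde D_{i+1,j+1}$ therefore lies in $[0,\kappa]$, and it equals $\kappa$ wherever $\tilde D_{ij}\ne D_{ij}$. Summing along each of the $2N+1$ diagonals gives (a) and (b).

For a lattice edge $e$ from $x$ to $x'=x+(1,0)$ or $x'=x+(0,1)$, let $A_e=\tilde D_x-\mathbb E_x\tilde D_{x'}$. This is at most the diagonal drift at $x$, so $0\le A_e\le\kappa$. It vanishes unless $x\in[0,N]^2$, and only such edges are included below. For any infinite increasing lattice path from a site $y$, telescoping gives
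$$\Delta_y\tilde D_y=\sum_{e\text{ on the path}}\Delta_yA_e .$$

Average this identity over the Pólya urn path from $y$, whose position after $l$ steps is uniform on the $l+1$ possible sites. If $k_y(e)$ is the probability that this path uses $e$, then
$$\sum_ek_y(e)^2\le\sum_{l=0}^{2N}\frac1{l+1}\le C\log N .$$
By the Cauchy–Schwarz inequality and orthogonality,
$$\sum_y\|\Delta_y\tilde D_y\|_2^2\le C\log N\sum_e\sum_y\|\Delta_yA_e\|_2^2\le C\log N\sum_e\|A_e\|_2^2 .$$
This proves (c). □

### 2.3. Two continuations of the logarithm.

**LEMMA 2.2.** *Let $V$ be bounded, real and $\mathcal F_{\sigma,\tau}$-measurable. Put $V_{s,t}=\mathbb E[V\mid\mathcal F_{s,t}]$ and*
$$d=V-V_{\sigma,0}-V_{0,\tau}+V_{0,0}.$$
*Suppose that along each edge path to $(\sigma,\tau)$ there is a continuous supermartingale $R\ge0$, with initial value at most $\kappa$, such that*
$$\big|\log|f_{s,t}|-V_{s,t}\big|\le R\qquad\text{whenever }R\le1 .$$
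*Let $\xi$ and $\xi'$ be the values at $\sigma$ and $\tau$ of holomorphic martingales in $Z$ and $W$, respectively, both bounded by $1$. Then*
$$|\mathbb E[d\,\bar\xi\xi']|\le C(\mathbb Ed^2+\kappa).$$

PROOF. Write $\omega=\mathbb Ed^2+\kappa$. If $\kappa\ge1$, the result follows from $|d|\le d^2+1$. Assume $\kappa<1$, which implies $f(p)\ne0$.

Choose holomorphic martingales $X$ in $Z$ and $Y$ in $W$ with real parts $V_{s,0}-V_{0,0}$ and $V_{0,t}-V_{0,0}$. Set
$$h_{s,t}=f_{s,t}\,e^{-X_s-Y_t}/f(p).$$
Then $h_{0,0}=1$, and along either edge path
$$\big|\log|h_{s,t}|-\mathbb E[d\mid\mathcal F_{s,t}]\big|\le R+\kappa\qquad\text{whenever }R\le1. \tag{1}$$

Follow the principal logarithm $\operatorname{Log}h$ along the $k$th edge path, stopping if $|\operatorname{Log}h|$ or $R$ reaches $1$. Let $\Omega_k$ be the event that this happens, and let $\Lambda_k$ be the final value. Thus $|\Lambda_k|\le1$.

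By Itô's formula, the stopped logarithm is an integral against $dZ$ on one leg and against $dW$ on the other. Hence $\mathbb E\Lambda_k^2=0$. Together with (1) and optional stopping, this gives
$$\mathbb E|\Lambda_k|^2=2\,\mathbb E(\operatorname{Re}\Lambda_k)^2\le C\omega,\qquad
\mathbb P(\Omega_k)\le\mathbb E|\Lambda_k|^2+\kappa\le C\omega .$$
The stopped conditional expectation of $d$ equals $d$ off $\Omega_1$. Using (1) again,
$$\mathbb E|\operatorname{Re}\Lambda_1-d|\le2\kappa+2\|d\|_2\,\mathbb P(\Omega_1)^{1/2}\le C\omega .$$
Off $\Omega_1\cup\Omega_2$, both $\Lambda_1$ and $\Lambda_2$ equal $\operatorname{Log}h_{\sigma,\tau}$. Therefore
$$\mathbb E|\Lambda_1+\bar\Lambda_2-2d|\le C\omega . \tag{2}$$

Given $\mathcal F_\sigma$, the variable $\Lambda_1$ is a constant plus the final value of a bounded holomorphic martingale in $W$. Hence $\mathbb E[\Lambda_1\xi'\mid\mathcal F_\sigma]=0$, and so $\mathbb E[\Lambda_1\bar\xi\xi']=0$. Symmetrically, $\mathbb E[\Lambda_2\xi\mid\mathcal G_\tau]=0$, and so $\mathbb E[\bar\Lambda_2\bar\xi\xi']=0$. The lemma now follows from (2). □

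### 2.4. Approximate products.

**PROPOSITION 2.1.** *There is an absolute constant $c_{2.1}>0$ with the following property. Let $\lambda,\varepsilon>0$. Let $g^1,g^2\ge0$ be superharmonic, and suppose that the numbers $a_k=g^k(p)$ satisfy $a_1\le4$ and $a_1-a_2=1$. Assume that*
$$\log^+|f|=\lambda(g^1-g^2)\qquad\text{on }\{g^1\le20\}.$$
*Let $M$ and $M'$ be probability densities, measurable with respect to $\mathcal F_S$ and $\mathcal G_T$, respectively, each vanishing with probability at least $1/2$. If*
$$\mathbb E\sqrt{g^k_{S,T}MM'}\ge(1-\varepsilon)\sqrt{a_k},\qquad k=1,2, \tag{3}$$
*then $\varepsilon\ge c_{2.1}/\sqrt{\log(2+\lambda)}$.*

PROOF. If $\lambda<20$, replace $f$ by a power of itself so that $20\le\lambda\le40$. We may thus assume $\lambda\ge20$. Let $K\ge40$ be a large absolute constant, and put
$$N=\lceil K\lambda\rceil,\qquad\kappa=K\varepsilon/N .$$
It suffices to derive a contradiction from the assumption
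$$K\varepsilon\sqrt{\log N}\le1/K. \tag{4}$$

*Step 1: a grid.* Write $\mathbb E[M\mid\mathcal F_s]=1+\operatorname{Re}X_s$, with $X_s$ holomorphic in $Z$. Let $\sigma_*=S\wedge\inf\{s:|X_s|=1/2\}$. On $\{M=0\}$ we have $|X_{\sigma_*}|=1/2$. Starting from $\sigma_0=0$, define
$$\sigma_i=\sigma_*\wedge\inf\{s>\sigma_{i-1}:|X_s-X_{\sigma_{i-1}}|=N^{-1/2}\}.$$
Put $\xi_i=X_{\sigma_i}-X_{\sigma_{i-1}}$ and $X=X_{\sigma_N}$.

If $\pi=\mathbb P(\sigma_N<\sigma_*)$, then $\mathbb E|X|^2=\sum\mathbb E|\xi_i|^2\ge\pi$, and also $\mathbb E|X|^2\ge(1/2-\pi)/4$. Hence $\mathbb E|X|^2\ge1/10$.

Define $\tau_j$, $\xi'_j$ and $Y$ from $M'$ in the same way. The variable
$$\Pi=\mathbb E_{NN}[MM']=(1+\operatorname{Re}X)(1+\operatorname{Re}Y)$$
takes values in $[1/4,9/4]$ and satisfies
$$\mathbb E[\Pi\bar XY]=\tfrac14\,\mathbb E|X|^2\,\mathbb E|Y|^2\ge1/400. \tag{5}$$

*Step 2: a decomposition of $\log|f|$.* Let $\gamma_k=g^k_{\sigma_N,\tau_N}$, so that $\mathbb E\gamma_k\le a_k$. By (3) and the conditional Cauchy–Schwarz inequality, $\mathbb E\sqrt{\gamma_k\Pi}\ge(1-\varepsilon)\sqrt{a_k}$. Thus
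$$\mathbb E\big(\sqrt{\gamma_k}-\sqrt{a_k\Pi}\big)^2+(a_k-\mathbb E\gamma_k)\le8\varepsilon. \tag{6}$$

Let $\mathcal E$ be the event that $|\gamma_k-a_k\Pi|\le1/16$ for both $k$. Off $\mathcal E$, we have
$$1+\gamma_1+\gamma_2\le C\sum_k\big(\sqrt{\gamma_k}-\sqrt{a_k\Pi}\big)^2 .$$
Define
$$\mu_1=\gamma_11_{\mathcal E},\qquad\mu_2=\gamma_21_{\mathcal E}-1_{\mathcal E^c},\qquad U=\mu_1-\mu_2,$$
and, for $s\le\sigma_N$ and $t\le\tau_N$,
$$D^k_{s,t}=g^k_{s,t}-\mathbb E[\mu_k\mid\mathcal F_{s,t}].$$
Since $\mu_k\le\gamma_k$, each $D^k$ is a nonnegative supermartingale. Also $\mu_1\le10$ and $1/8\le U\le10$. From (6),
$$D^k_{0,0}\le C\varepsilon,\qquad\|U-\Pi\|_2^2\le C\varepsilon. \tag{7}$$
Wherever $D^1,D^2\le1/10$, we have $g^1\le20$ and $g^1-g^2>0$. At such times,
$$\log|f_{s,t}|=\lambda\big(\mathbb E[U\mid\mathcal F_{s,t}]+D^1_{s,t}-D^2_{s,t}\big). \tag{8}$$

*Step 3: one cell of the grid.* Apply Lemma 2.1 to each $D^k$ on the grid. By (4), $\tilde D^k\le1/20$. The variables $e_{ij}=\Delta_{ij}(\tilde D^1_{ij}-\tilde D^2_{ij})$ satisfy
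$$\sum\|e_{ij}\|_2^2\le C/K^2 .$$
Let $G_{ij}$ be the event that $D^k=\tilde D^k$ at $(i-1,j-1)$ for both $k$. By (7) and Lemma 2.1(b),
$$\sum\mathbb P(G_{ij}^c)\le CN^2/K .$$

On the cell $[\sigma_{i-1},\sigma_i]\times[\tau_{j-1},\tau_j]$, set
$$V=\mathbb E_{ij}U+\tilde D^1_{ij}-\tilde D^2_{ij},\qquad
R^k_{s,t}=D^k_{s,t}-\mathbb E[\tilde D^k_{ij}\mid\mathcal F_{s,t}].$$
Each $R^k$ is a nonnegative supermartingale there. On $G_{ij}$ its initial value is at most $\kappa$, by Lemma 2.1(a).

Let $R=\lambda(R^1+R^2)$. If $R\le1$, then $D^1,D^2\le1/10$, so (8) gives $|\log|f_{s,t}|-\lambda V_{s,t}|\le R$. We may therefore apply Lemma 2.2, conditionally on the past, to $\lambda V$, $\sqrt N\xi_i$ and $\sqrt N\xi'_j$. Since $\Delta_{ij}V=\Delta_{ij}U+e_{ij}$, the result is
$$\big|\mathbb E[(\Delta_{ij}U+e_{ij})\bar\xi_i\xi'_j;G_{ij}]\big|\le\frac CN\big(\lambda\|\Delta_{ij}U+e_{ij}\|_2^2+\kappa\big).$$

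*Step 4: summation.* We have $\mathbb E[U\bar XY]=\sum\mathbb E[(\Delta_{ij}U)\bar\xi_i\xi'_j]$. Moreover, $|\xi_i\xi_j'|\le1/N$ and $\sum\|\Delta_{ij}U\|_2^2\le100$. By Step 3 and the Cauchy–Schwarz inequality,
$$|\mathbb E[U\bar XY]|\le\frac1N\sum\mathbb E[|\Delta_{ij}U|;G_{ij}^c]+\frac1N\sum\mathbb E|e_{ij}|+\frac{C\lambda}N+CN\kappa\le\frac C{\sqrt K}.$$
By (4) and (7), the same bound holds with $\Pi$ in place of $U$. For large $K$ this contradicts (5). □

### 2.5. Mass on small product sets.

Fix a small $\eta>0$ and put
$$B=\lfloor\eta^{-3/4}\rfloor,\qquad J=\lceil\log^2(1/\eta)\rceil,\qquad H=2^{(B+1)J+1},\qquad\beta=\eta^{1/10}.$$
In this section and in Lemma 2.3, assume that $g$ is a strictly positive superharmonic function and that
$$0<\lambda\le e^{J/\eta},\qquad v=\lambda^{-1}\log^+|f|,\qquad g\ge v\wedge H^2. \tag{9}$$
The function $\delta=g-v$ is superharmonic, and it is nonnegative wherever $g<H^2$.

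**PROPOSITION 2.2.** *The following holds when $\eta$ is less than an absolute constant. Suppose $1\le g(p)\le H$. If $E\in\mathcal F_S$ and $F\in\mathcal G_T$ each have probability at most $2^{-B}$, then*
$$\mathbb E^p[v_{S,T}\wedge H;E\cap F]\le\beta g(p)+8\delta(p).$$

PROOF. Let $\psi=(v_{S,T}\wedge H)1_{E\cap F}$, and suppose that $\mathbb E\psi>\beta g(p)+8\delta(p)$. Let $\mathbb Q$ be the probability measure with density $\psi/\mathbb E\psi$. We will find a point at which Proposition 2.1 is violated.

Define
$$\tilde g=H^2\wedge\max(g,2g-v).$$
On the open set $\{\tilde g<H^2\}$ this equals $2g-v$, and elsewhere it takes its maximum value. Hence $\tilde g$ is superharmonic. Also $\tilde g(p)\le2g(p)$, and both $g_{S,T}$ and $\tilde g_{S,T}$ dominate $\psi$.

For $0\le i\le B$, let
$$S_i=S\wedge\inf\{s:\mathbb P(E\mid\mathcal F_s)=2^i\,\mathbb P(E)\},$$
and define $T_j$ from $F$ in the same way. In this proof the subscript $ij$ refers to the time $(S_i,T_j)$. Put $u_{ij}=\mathbb E_{ij}\psi$, so that $u_{ij}\le\min(H,g_{ij},\tilde g_{ij})$.

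For $i,j<B$, define on $\{u_{ij}>0\}$ the conditional probability densities
$$\hat u=\frac{u_{i+1,j+1}}{u_{ij}},\qquad M=\frac{u_{i+1,j}}{u_{ij}},\qquad M'=\frac{u_{i,j+1}}{u_{ij}} .$$
Given the past, $M$ depends only on $Z$ and $M'$ only on $W$.

The variable $\mathbb P(E\mid\mathcal F_{S_i})$ takes only the values $0$ and $2^i\mathbb P(E)$. When it is nonzero, it therefore falls to $0$ at the next step with conditional probability $1/2$. Thus $M$ vanishes with conditional probability at least $1/2$, and so does $M'$.

Consider the three variables
$$q_1=MM',\qquad q_2=g_{i+1,j+1}/g_{ij},\qquad q_3=\tilde g_{i+1,j+1}/\tilde g_{ij}.$$
Each has conditional mean at most $1$. Since $\log x\ge2(1-x^{-1/2})$, the relative entropies $I^k_{ij}=\mathbb E_{ij}[\hat u\log(\hat u/q_k)]$ satisfy
$$I^k_{ij}\ge2\big(1-\mathbb E_{ij}\sqrt{\hat uq_k}\big)\ge0. \tag{10}$$

The sums of these entropies telescope. By Jensen's inequality, $\ell_{ij}=\mathbb E_{\mathbb Q}\log u_{ij}$ lies between $\log u_{00}$ and $\log H$. Hence
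$$\sum_{i,j<B}\mathbb E_{\mathbb Q}I^1_{ij}=\ell_{BB}-\ell_{B0}-\ell_{0B}+\ell_{00}\le\log(H/\beta).$$
Likewise $\ell'_{ij}=\mathbb E_{\mathbb Q}\log(g_{ij}/u_{ij})$ lies in $[0,\log(2/\beta)]$, and $\mathbb E_{\mathbb Q}I^2_{ij}=\ell'_{ij}-\ell'_{i+1,j+1}$. Summing along diagonals gives
$$\sum_{i,j<B}\mathbb E_{\mathbb Q}I^2_{ij}\le2B\log(2/\beta).$$
The same estimate holds for $I^3$. The three sums total at most $CBJ$. We can therefore fix $(i,j)$ such that, with $\mathbb Q$-probability at least $1/2$,
$$I^1_{ij}+I^2_{ij}+I^3_{ij}\le CJ/B. \tag{11}$$

Next we check that, with $\mathbb Q$-probability greater than $1/2$,
$$g_{ij}/2\le v_{ij}\le g_{ij}\le H^{3/2}. \tag{12}$$
Follow the first edge path to $(S_i,T_j)$, stopping if $g$ reaches $H^{3/2}$. The event $O$ that this happens satisfies
$$\mathbb Q(O)\le\frac H{u_{00}}\cdot\frac{g(p)}{H^{3/2}}\le\frac1{\beta\sqrt H}<\frac14 .$$
The stopped process $\delta$ is a nonnegative supermartingale. If $O$ does not occur and (12) fails, then $u_{ij}\le g_{ij}\le2\delta_{ij}$. The $\mathbb Q$-probability of this event is at most $2\delta(p)/u_{00}\le1/4$. This proves the assertion.

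Now condition on a past for which $u_{ij}>0$ and both (11) and (12) hold. Let $p'=(Z_{S_i},W_{T_j})$. Make $q_2$ and $q_3$ into probability densities by placing their missing mass on an extra point. Then (10), (11) and the triangle inequality for the $L^2$ distances between square roots give
$$\mathbb E_{ij}\sqrt{q_kMM'}\ge1-CJ/B,\qquad k=2,3 .$$

Set $g^1=2g/v(p')$ and $g^2=\tilde g/v(p')$. By (12), $g^1(p')\le4$. On $\{g^1\le20\}$ we have $2g<H^2$, so there
$$\log^+|f|=\lambda v(p')(g^1-g^2).$$
In particular $g^1(p')-g^2(p')=1$. Proposition 2.1, applied from $p'$, yields
$$\frac{CJ}B\ge\frac{c_{2.1}}{\sqrt{\log(2+\lambda H^2)}}\ge c\sqrt{\frac\eta J}$$
with an absolute $c>0$. Since $1/B$ is of order $\eta^{3/4}$, this is false for small $\eta$. □

### 2.6. A maximum principle.

Let $\partial(\mathbb D^2)$ denote the topological boundary, where at least one coordinate has modulus $1$. Write $v^*=\sup_{s,t}v_{s,t}$.

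**LEMMA 2.3.** *Let $\eta$ be as in Proposition 2.2. Assume (9), and assume also that $g\ge2(v\wedge H^2)$ on $\partial(\mathbb D^2)$. Put $e=\beta g+10\delta$. If $1\le g(p)\le2$, then*
$$v(p)\le(2/3)^JH\,\mathbb P^p(v^*\ge H)+\tfrac12g(p)+Je(p).$$

PROOF. For a starting point $p$ and a stopping time $\sigma$ of $Z$, let
$$\Gamma(p,\sigma)=H\,\mathbb P^p(v_{s,t}\ge H\text{ for some }s\le\sigma,\ t\ge0),\qquad
\mathcal R(p,\sigma)=\mathbb E^p[v_{\sigma,0}\wedge H].$$
I show by induction on $k$ that, for every $\sigma$ and every $p$ with $1\le g(p)\le2^{-(B+1)k}H$,
$$v(p)\le(2/3)^k\Gamma(p,\sigma)+\mathcal R(p,\sigma)+ke(p). \tag{13}$$
The lemma is the case $k=J$, $\sigma=\zeta$, because the boundary hypothesis gives $\mathcal R(p,\zeta)\le g(p)/2$.

For $k=0$, stop the submartingale $v_{s,0}$ at $\sigma$ or on reaching $H$, whichever comes first.

Let $k\ge1$, and define
$$\begin{aligned}
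S&=\sigma\wedge\inf\{s:g_{s,0}=2^Bg(p)\},\\
S'&=\sigma\wedge\inf\{s:g_{s,0}=2^{B+1}g(p)\},\\
T&=\zeta'\wedge\inf\{t:g_{0,t}=2^Bg(p)\}.
\end{aligned}$$
Let $E$, $E'$ and $F$ be the events that the respective levels are attained at these times. Optional stopping gives
$$\mathbb P(E)\le2^{-B},\qquad\mathbb P(F)\le2^{-B},\qquad\mathbb P(E'\mid\mathcal F_S)\le1/2 .$$
On the two axes up to these times we have $g\le H$, so $\delta$ and $e$ are nonnegative supermartingales there.

Consider the events
$$\begin{aligned}
A_1&=E'\cap\{v_{s,t}\ge H\text{ for some }S'\le s\le\sigma,\ t\ge0\},\\
A_2&=F\cap\{v_{s,t}\ge H\text{ for some }s\le S,\ t\ge T\}.
\end{aligned}$$
Since $A_2\in\mathcal F_{S,\zeta'}$, at least half of its probability lies outside $E'$. Consequently,
$$H\,\mathbb P(A_1)+\tfrac12H\,\mathbb P(A_2)\le\Gamma(p,\sigma). \tag{14}$$

First use $v(p)\le\mathbb Ev_{S',0}$. On $E'$, apply the induction hypothesis from time $(S',0)$, with the remaining part of $\sigma$. Off $E'$, we have $v_{S',0}=v_{\sigma,0}\wedge H$. Hence
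$$v(p)\le(2/3)^{k-1}H\,\mathbb P(A_1)+\mathcal R(p,\sigma)+(k-1)e(p). \tag{15}$$

Next use $v(p)\le\mathbb Ev_{0,T}$. Off $F$, the point $W_T$ is on the circle, so the boundary hypothesis gives $v_{0,T}\le\delta_{0,T}$. On $F$, apply the induction hypothesis from time $(0,T)$, with the stopping time $S$. This gives
$$v(p)\le\delta(p)+(2/3)^{k-1}H\,\mathbb P(A_2)+\mathbb E[v_{S,T}\wedge H;F]+(k-1)e(p).$$
By Proposition 2.2, the contribution of $E$ to the last expectation is at most $\beta g(p)+8\delta(p)$. On $E^c$ we have $S=\sigma$, so the contribution of $E^c$ is at most
$$\mathbb E[g_{S,T};E^c]\le\mathbb E[v_{S,0}+\delta_{S,0};E^c]\le\mathcal R(p,\sigma)+\delta(p).$$
Therefore
$$v(p)\le(2/3)^{k-1}H\,\mathbb P(A_2)+\mathcal R(p,\sigma)+ke(p). \tag{16}$$

Add $2/3$ of (15) to $1/3$ of (16), and use (14). The result is (13). □

Write $\phi=\log^+|f|$, and put
$$\phi^*=\sup_{s,t}\phi_{s,t},\qquad\phi^\partial=\sup_t\phi_{\zeta,t}\vee\sup_s\phi_{s,\zeta'} .$$

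**PROPOSITION 2.3.** *For every $b>0$ there is $\eta_b>0$, independent of $f$, such that for $0<\eta\le\eta_b$ and every $p\in\overline{\mathbb D}{}^2$,*
$$\phi(p)^{1-3\eta}\le1+\eta^b\,\mathbb E^p(\phi^*)^{1-2\eta}+2\,\mathbb E^p(\phi^\partial)^{1-3\eta}.$$

PROOF. Let $G(p)$ denote the right side. Up to a time change, Brownian motion from $z$ is the image of Brownian motion from $0$ under $x\mapsto(x+z)/(1+\bar zx)$. If $z\to z_0\in\mathbb T$, these images converge uniformly to $z_0$ for every path that avoids $-z_0$, and hence almost surely. By dominated convergence, $G$ is continuous on $\overline{\mathbb D}{}^2$. By the strong Markov property, it is superharmonic.

Suppose that the maximum of $\phi^{1-3\eta}/G$ exceeds $1$, and let it be attained at $p$. Put $\lambda=\phi(p)>1$ and $v=\phi/\lambda$. Since $G(p)<\lambda^{1-3\eta}$,
$$\lambda^{1-2\eta}\le\mathbb E^p(\phi^*)^{1-2\eta}\le\eta^{-b}\lambda^{1-3\eta}.$$
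It follows that $\lambda\le\eta^{-b/\eta}\le e^{J/\eta}$ for small $\eta$. Chebyshev's inequality also gives
$$H\,\mathbb P^p(v^*\ge H)\le H^{2\eta}\eta^{-b}.$$

By the choice of $p$, we have $G/G(p)\ge v^{1-3\eta}$ everywhere. On $\partial(\mathbb D^2)$ we have $G\ge2\phi^{1-3\eta}$, so $G/G(p)\ge2v^{1-3\eta}$ there. Since $v\wedge H^2\le H^{6\eta}v^{1-3\eta}$, the function
$$g=H^{6\eta}G/G(p)$$
satisfies (9) and the boundary hypothesis of Lemma 2.3. Moreover,
$$0\le\delta(p)=g(p)-1=H^{6\eta}-1\le CJ\eta^{1/4}.$$
Lemma 2.3 now gives
$$1\le(2/3)^JH^{2\eta}\eta^{-b}+\tfrac12H^{6\eta}+CJ(\eta^{1/10}+J\eta^{1/4}).$$
The right side does not depend on $f$, and it tends to $1/2$ as $\eta\to0$. This is a contradiction for small $\eta$. □

### 2.7. Convergence results.

From here on, constants may depend on $n$.

PROOF OF THEOREM 1.2. First let $f$ be holomorphic near $\overline{\mathbb D}{}^n$. Put
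$$\phi=\log^+|f|,\qquad I=\int_{\mathbb T^n}\phi\,dm,\qquad\mathcal M(\eta)=\mathbb E^0(1\vee\phi^*)^{1-\eta},\qquad\nu_n=\frac{n(n+1)}2,$$
where $\phi^*=\sup_{\mathbf t}\phi(Z_{\mathbf t})$. I prove by induction on $n$ that
$$\mathcal M(\eta)\le C\eta^{-\nu_n}(1+I),\qquad0<\eta<1. \tag{17}$$
For $n=1$, this follows by integrating Doob's inequality $\mathbb P^0(\phi^*>x)\le I/x$.

Let $n\ge2$, and let $\phi^\partial$ be the supremum of $\phi(Z_{\mathbf t})$ over those $\mathbf t$ with $t_1=\zeta_1$ or $t_2=\zeta_2$. Apply the induction hypothesis with one variable fixed on $\mathbb T$, and integrate over that variable. This gives
$$\mathbb E^0(\phi^\partial)^{1-\eta}\le C\eta^{-\nu_{n-1}}(1+I).$$

Now apply Proposition 2.3 with $b=n+1$ in the first two variables, holding the others fixed. For small $\eta$, the Markov property gives
$$(1\vee\phi(Z_{\mathbf t}))^{1-3\eta}\le\mathbb E^0[\Xi\mid\mathcal F_{\mathbf t}],\qquad
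\Xi=3+\eta^{n+1}(\phi^*)^{1-2\eta}+2(\phi^\partial)^{1-2\eta},$$
where $\mathcal F_{\mathbf t}$ is the product filtration. Doob's inequality, iterated over the $n$ parameters as in Cairoli [4], says that for $q>1$,
$$\Big\|\sup_{\mathbf t}\mathbb E^0[\Xi\mid\mathcal F_{\mathbf t}]\Big\|_q\le\Big(\frac q{q-1}\Big)^n\|\Xi\|_q .$$
Take $q=(1-\eta)/(1-2\eta)$, for which $(q/(q-1))^{nq}\le C\eta^{-n}$. Since $\nu_n=\nu_{n-1}+n$, we obtain
$$\mathcal M(3\eta)\le C\eta\,\mathcal M(\eta)+C\eta^{-\nu_n}(1+I),\qquad0<\eta\le\eta_0,$$
with $C$ and $\eta_0$ depending only on $n$.

Decrease $\eta_0$ so that $3^{\nu_n}C\eta_0\le1/2$. The quantity $\Sigma=\sup_{\eta\le3\eta_0}\eta^{\nu_n}\mathcal M(\eta)$ is finite, because $\phi$ is bounded. The last inequality gives
$$\Sigma\le\Sigma/2+3^{\nu_n}C(1+I).$$
This proves (17) for $\eta\le3\eta_0$. The remaining values follow because $\mathcal M$ is nonincreasing.

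For general $f\in\mathcal N(\mathbb D^n)$, apply (17) to $f_\rho(z)=f(\rho z)$. Since $f^*\le\liminf_{\rho\to1}f_\rho^*$, Fatou's lemma gives the Brownian estimate.

To pass to Stolz domains, I use the loop argument of Burkholder, Gundy and Silverstein [3]. Let $z\in C_{\theta,r}$. Under $\mathbb P^0_\theta$, the motion $Z^k$ hits the disc of radius $(1-|z_k|)/8$ about $z_k$ with probability bounded below in terms of $r$; see [17], Proposition 2.1. It then has probability bounded below of making a closed loop around $z_k$ before leaving the concentric disc of radius $(1-|z_k|)/2$. This follows from the support theorem, scaling, and Harnack's inequality for the Poisson kernel.

By independence, all $n$ loops occur with probability at least $c_{n,r}>0$. On that event, the maximum principle in each variable gives $|f(z)|\le f^*$. Integrating over $\theta$,
$$c_{n,r}\,m(f_r^\angle>x)\le\mathbb P^0(f^*>x),\qquad x>0 .$$
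The nontangential estimate follows. □

PROOF OF THEOREM 1.1. The passage from boundedness to convergence is a probabilistic form of Calderón's argument [5]. By Theorem 1.2, $f^\angle_{1/2}$ is finite almost everywhere. It is therefore enough to prove convergence almost everywhere on $E=\{f^\angle_{1/2}\le K\}$, for each $K$.

For $z\in\overline{\mathbb D}{}^n$ and a bounded Borel function $\Phi$ on $\mathbb T^n$, let $P[\Phi](z)$ be the $\mathbb P^z$-expectation of $\Phi$ at the terminal point of the motions. Put $\chi=P[1_{E^c}]$.

Seen from any $z$, the set of $\theta$ with $z\in\overline{C_{\theta,1/2}}$ has product harmonic measure bounded below. Hence there is $c_0\in(0,1)$ such that $\chi(z)\le c_0$ forces $z\in\overline{C_{\theta,1/2}}$ for some $\theta\in E$. In that case $|f_\rho(z)|\le K$ for all $\rho<1$.

Start from a point $z$ with $\chi(z)<c_0$, and run all coordinates with the same clock. Stop if the continuous martingale $\chi(Z)$ reaches $c_0$, which has probability at most $\chi(z)/c_0$. If this happens, then $|f_\rho-P[f_\rho1_E]|\le2K$ at the stopping point. Otherwise the motion ends in $E$, where the difference vanishes. By optional stopping,
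$$|f_\rho(z)-P[f_\rho1_E](z)|\le2K\chi(z)/c_0 .$$
Let $\Phi$ be a weak-star limit point of the uniformly bounded functions $f_\rho1_E$ as $\rho\to1$. Then
$$|f-P[\Phi]|\le2K\chi/c_0\qquad\text{on }\mathbb D^n\cap\{\chi<c_0\}. \tag{18}$$

The Poisson integral of a bounded function converges to that function almost everywhere, both unrestrictedly and along multiparameter Brownian paths. Indeed, this is immediate for continuous data, and it extends by the iterated $L^2$ maximal inequalities [4, 10]. Thus, at almost every $\theta\in E$, we have $P[\Phi]\to\Phi(\theta)$ and $\chi\to0$ in both senses. By (18), $f\to\Phi(\theta)$ in both senses. □

PROOF OF COROLLARY 1.1. For $\theta$ in the product of the spheres, consider the slice $f_\theta(x)=f(x_1\theta_1,\dots,x_n\theta_n)$ on $\mathbb D^n$. By rotation invariance and monotone convergence, $\|f_\theta\|_{\mathcal N}$ is integrable in $\theta$. Theorem 1.1 and Fubini's theorem show that
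$$\Phi(\theta)=\lim_{\rho_1,\dots,\rho_n\to1}f(\rho_1\theta_1,\dots,\rho_n\theta_n)$$
exists almost everywhere.

For $a\in\mathbb C$ and $0<\varepsilon<1$, put $\psi=\log(1+|f-a|)$ and
$$\psi_\varepsilon(\theta)=\sup_{1-\varepsilon<\rho_k<1}\psi(\rho_1\theta_1,\dots,\rho_n\theta_n).$$
Theorem 1.2, applied to the slices, gives $\psi_\varepsilon^{1/4}\in L^2$.

For a nonnegative subharmonic function $u$ on a Euclidean ball, the value of $u^{1/4}$ at the center is at most a dimensional constant times its average over the ball. This is the inequality of [8], Section 9, whose proof uses only subharmonicity. Apply it near $0$ to the plurisubharmonic function $\psi$, composed with a product of automorphisms taking $0$ to $z$.

Suppose $z_k$ lies in a fixed admissible region at $\theta_k$. By the standard formulas for automorphisms [14], the $k$th automorphism has real Jacobian comparable to $(1-|z_k|)^{d_k+1}$ on $\frac12\mathbb B^{d_k}$. It maps that ball into
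$$\{\rho\omega:1-\rho\le C(1-|z_k|),\ \omega\in Q_k\},$$
where $Q_k$ is the set of unit vectors $\omega$ with $|1-\langle\omega,\theta_k\rangle|\le C(1-|z_k|)$. Here $C$ depends on the dimensions and the apertures. For $z$ close enough to $\theta$, it follows that
$$\psi(z)^{1/4}\le\frac C{|Q|}\int_Q\psi_\varepsilon^{1/4},\qquad Q=Q_1\times\dots\times Q_n .$$

The iterated Hardy–Littlewood operator for these nonisotropic balls is bounded on $L^2$, so the averages converge to $\psi_\varepsilon(\theta)^{1/4}$ almost everywhere. Let $\varepsilon\to0$ along a sequence. For almost every $\theta$, and simultaneously for all $a$ in a countable dense set, the admissible upper limit satisfies
$$\limsup_{z\to\theta}\log(1+|f(z)-a|)\le C\log(1+|\Phi(\theta)-a|).$$
Letting $a\to\Phi(\theta)$ completes the proof. □
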